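\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Main Theorem}

\newcommand{\eop}{\hspace*{\fill}{\footnotesize $\blacksquare$}\par\medskip}
\newcommand{\pf}{{\em Proof}.\quad}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hW}{\mathcal{W}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Part}[2]{\bigskip\begin{center}{\bf #1}\\[4pt]{\bf #2}\end{center}}

\title{The nilpotency class of elation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsection*{abstract}
Frohardt proved in 1988 that the elation group of a finite elation generalized quadrangle (EGQ) of order $(s,t)$ with $s\le t$ is a $p$-group. His theorem puts no bound on the nilpotency class or the exponent of this group. We determine the sharp bounds, with no hypothesis on the Kantor family or on the elation point. More precisely,
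\begin{itemize}
\item[--] we show that for $s\le t$ the elation group has class at most $2$, and that its exponent is $p$ for odd $p$ and at most $4$ for $p=2$;
\item[--] we identify its derived group with the group of symmetries about the elation point, except when $s=t$ is even;
\item[--] we show that every EGQ of order $(s,s^2)$ is a translation quadrangle, and that every EGQ of order $(t^2,t)$ is a skew translation quadrangle;
\item[--] as a by-product, we bound the degree of a translation net of order $s$ by $O(s^{2/3})$ when its translation group is a $p$-group which is not elementary abelian. The exponent $2/3$ is optimal.
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a group of order $s^2t$, with $s,t\ge2$, and for $0\le i\le t$ let $A_i\le A_i^*$ be subgroups of orders $s$ and $st$. These subgroups form a {\em Kantor family} of type $(s,t)$ if
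\begin{itemize}
\item[(K1)] $A_iA_j\cap A_k=1$ for distinct $i,j,k$;
\item[(K2)] $A_i^*\cap A_j=1$ for distinct $i,j$.
\end{itemize}
Their cosets then define a generalized quadrangle of order $(s,t)$ \cite{Kantor}. The quadrangles which arise are the {\em elation generalized quadrangles} (EGQs), and $G$ is the {\em elation group}. Up to duality and Payne derivation, all known finite generalized quadrangles are obtained in this way. It is therefore a basic problem to find out which groups admit a Kantor family; see \cite{Fro,ChenFro,Hach,LEGQ}. The principal general result is the following.

\begin{theorem}[Frohardt \cite{Fro}]\label{fro}
If $G$ admits a Kantor family of type $(s,t)$ with $s\le t$, then $G$ is a $p$-group for some prime $p$.
\end{theorem}

\subsection{From $p$-groups to the class problem}

The axioms prescribe only orders and intersections of subgroups, so the next question is how far from abelian such a $p$-group can be.

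\begin{question}\label{problem}
How large can the nilpotency class and the exponent of the groups in Theorem \ref{fro} be?
\end{question}

The known examples are elementary abelian, or belong to the classical quadrangles $\hW(q)$ and $\hH(4,q^2)$ and have class $2$. Two neighbouring problems show that such evidence can mislead. For $q$ even, Rostermundt \cite{Rost} and K. Thas \cite{Basic} found a second elation group of $\hH(3,q^2)$, of class $3$; here $s>t$. Also, Feng and Li \cite{FengLi} showed that groups acting sharply transitively on all the points of a finite generalized quadrangle can have arbitrarily large class.

\subsection{The known results}

To our knowledge, all earlier answers to Question \ref{problem} need an extra hypothesis. An EGQ is a {\em translation quadrangle} (TGQ) if $G$ is abelian. It is a {\em skew translation quadrangle} (STGQ) if the group $\bS\le G$ of symmetries about the elation point has the largest possible order, namely $t$.

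The first kind of hypothesis concerns the family. Chen and Frohardt \cite{ChenFro} study families with normal members, and Hachenberger \cite{Hach} shows that the class is at most $3$ if all the groups $A_i^*$ are abelian. The second kind is that a parameter is prime.

\begin{theorem}[Bloemen, J. A. Thas and Van Maldeghem \cite{BTVM}; Bamberg, Penttila and Schneider \cite{BPS}]
Let $p$ be a prime. An EGQ of order $(p,t)$ is classical. An EGQ of order $(s,p)$ is classical or a flock quadrangle.
\end{theorem}

The third kind is that the quadrangle is an STGQ. When $s\le t$, this forces $s=t$.

\begin{theorem}[\cite{Ghi,Central,BGS} for odd $s$; Ott \cite{Ott} and Feng \cite{Feng} for even $s$]\label{square}
An STGQ of order $(s,s)$ is isomorphic to $\hW(s)$ if $s$ is odd, and is a TGQ if $s$ is even.
\end{theorem}

\subsection{Main results}

We answer Question \ref{problem} in full. Below, $G'$ is the derived group, $\Phi(G)$ is the Frattini subgroup, and $X^\times=X\setminus\{1\}$.

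\begin{maintheorem}\label{main1}
Let $G$ admit a Kantor family of type $(s,t)$ with $s\le t$, and let $p$ be the prime dividing $|G|$.
\begin{itemize}
\item[{\rm(i)}] Each $A_i^*$ contains $\Phi(G)$, and so is normal in $G$. Each $A_i$ is elementary abelian.
\item[{\rm(ii)}] $G$ has class at most $2$, and $G'=\Phi(G)$ is elementary abelian. The exponent of $G$ is $p$ if $p$ is odd, and divides $4$ if $p=2$.
\item[{\rm(iii)}] Unless $s=t$ is even, we have $G'=\bS$, and the conjugacy class of each $a\in A_i^\times$ is $a\bS$.
\item[{\rm(iv)}] If $s<t$, then $(s,t)=(r^h,r^{h+1})$ for a power $r$ of $p$ and a positive integer $h$, and $G$ is abelian if and only if $h$ is odd.
\end{itemize}
\end{maintheorem}

The quadrangles $\hH(4,q^2)$ attain the bounds in (ii). The class $3$ examples above show that $s\le t$ cannot be dropped. The exception in (iii) is needed for $\hW(q)$ with $q$ even.

Every thick finite generalized quadrangle satisfies $\sqrt{s}\le t\le s^2$. At both ends of this interval we can say more.

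\begin{maintheorem}\label{main2}
Every EGQ of order $(s,s^2)$ is a TGQ. Every EGQ of order $(t^2,t)$ is an STGQ.
\end{maintheorem}

We do not determine the isomorphism types of the class $2$ groups, and we obtain no bound on the class for $s>t$.

\subsection{Origin of the method}

The guiding idea is taken from K. Thas's work on STGQs \cite[\S\S5--7]{Central}. He singles out the following property of an elation group with elation point $x$.
\begin{quote}
(*)\quad An element of $G$ which fixes a point $u\ne x$ collinear with $x$ fixes all points of the line $xu$.
\end{quote}
Equivalently, all the groups $A_i^*$ are normal. Assuming (*), he uses Benson's congruence to force certain elations to fix a line not on $x$, and an averaging argument to turn bounds on fixed elements into equalities. From the resulting conjugacy classes he deduces that $\bS$ is central. He also proves the second statement of Main Theorem \ref{main2} under the hypothesis (*).

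We carry this scheme over to EGQs in which no symmetries are given. The main new step is that (*) is proved rather than assumed. For this we average dimensions of fixed spaces in representations of $G$ over the members of the Kantor family. The group ring identity behind this, with its consequences for eigenvalues and linear characters, appears in Feng's paper \cite[\S2]{Feng}. We include the short proof (Lemma \ref{av}).

\subsection{Structure of the paper}

After some preliminaries, the paper has three parts.

\quad I. We prove that every EGQ with $s\le t$ has Property (*).

\quad II. We deduce the bound on the class, and then use fixed point counts to identify $G'$.

\quad III. We treat the two extremal orders.

The appendix contains the application to translation nets.

\section{Some preliminaries}

All quadrangles are finite and thick. Our reference for the basic theory is \cite{PT}.

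\subsection{Elation quadrangles}

Let $(\mS^x,G)$ be an EGQ of order $(s,t)$. Thus $G$ fixes each of the lines $L_0,\dots,L_t$ on $x$, and is sharply transitive on the {\em affine points}, that is, the points not collinear with $x$. A line not on $x$ is {\em affine}, and it has {\em type $i$} if it meets $L_i$. Each affine point is on exactly one line of each type, and $G$ preserves types.

Fix an affine point $y$. Then $A_i$ is the stabilizer of the line of type $i$ on $y$, and $A_i^*$ is the stabilizer of the point $u_i$ where this line meets $L_i$. As $G$-sets, the affine lines of type $i$ form $G/A_i$, and the points of $L_i\setminus\{x\}$ form $G/A_i^*$. The group $\bS$ consists of the elements of $G$ which fix every point collinear with $x$. Throughout we put
\[
r=t/s.
\]

\begin{observation}\label{basic}
Let $i\neq j$.
\begin{itemize}
\item[{\rm(i)}] We have $G=A_i^*A_j$ and $|A_i^*\cap A_j^*|=t$. An element of $G^\times$ fixing an affine line of type $j$ fixes no point of $L_i\setminus\{x\}$, and hence no affine line of type $i$.
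\item[{\rm(ii)}] $G$ is the disjoint union of $A_i^*$ and the $t$ sets $A_iA_k^\times$ with $k\ne i$. In particular, $A_0,\dots,A_t$ generate $G$.
\end{itemize}
\end{observation}

\pf The first two claims follow from (K2) by comparing orders. So $A_j$, and each of its conjugates, is sharply transitive on $L_i\setminus\{x\}$, which gives (i). The sets in (ii) are disjoint by (K1) and (K2), and their sizes add up to $st+ts(s-1)=|G|$. Finally, a group is generated by the complement of any proper subgroup. \eop

\subsection{Three standard results}

\begin{theorem}[Benson; {\cite[1.9.1]{PT}}]\label{benson}
Suppose that an automorphism of a quadrangle of order $(s,t)$ fixes $N_0$ points, and maps $N_1$ other points to collinear points. Then $(t+1)N_0+N_1\equiv st+1\pmod{s+t}$.
\end{theorem}

\begin{theorem}[{\cite[1.4.1]{PT}}]\label{bip}
Let $X,Y$ be disjoint sets, each consisting of at least two pairwise noncollinear points. If all points of $X$ are collinear with all points of $Y$, then $(|X|-1)(|Y|-1)\le s^2$.
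\end{theorem}

With $X=\{u_0,\dots,u_t\}$ and $Y=\{x\}\cup y^{\bS}$, this gives
\begin{equation}\label{sbound}
|\bS|\le s^2/t .
\end{equation}

\begin{theorem}[from {\cite[8.1.1]{PT}}]\label{whorl}
Let $s\le t$. A nontrivial automorphism which fixes $y$ and all lines on $x$ fixes no point of $L_i$ other than $x$ and $u_i$.
\end{theorem}

\Part{PART I}{PROPERTY (*)}

\section{Averaging over a Kantor family}

\subsection{Averaging lemma for representations}

In this subsection $s$ and $t$ are arbitrary. Let $V$ be a finite-dimensional unitary $G$-module with $V^G=0$. Write $e_i$ and $e_i^*$ for the orthogonal projections onto the fixed spaces of $A_i$ and $A_i^*$. These are the averages of the elements of $A_i$ and of $A_i^*$, as operators on $V$. Put $E=\sum_ie_i$.

For a linear character $\lambda$ of $G$, let $F(\lambda)$ be the number of indices $j$ such that $\lambda$ is trivial on $A_j$.

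\begin{lemma}[Averaging lemma]\label{av}
We have
\begin{equation}\label{op}
e_iE=(1+r)e_i-re_i^* .
\end{equation}
Moreover, the following hold.
\begin{itemize}
\item[{\rm(i)}] Let $\lambda\ne1$ be a linear character of $G$ which is trivial on $A_i$. Then $F(\lambda)=1$ if $\lambda$ is trivial on $A_i^*$, and $F(\lambda)=1+r$ otherwise.
\item[{\rm(ii)}] Let $\mu\ne1$ be a linear character of a subgroup $X\le G$. Then $\mu$ is trivial on $X\cap A_j$ for at most $(1+r)[G:X]$ indices $j$.
\end{itemize}
\end{lemma}

\pf The sum of all elements of $G$ acts as zero on $V$. By Observation \ref{basic}(ii), this says that
\[
st\,e_i^*+\sum_{j\ne i}se_i(se_j-1)=0,
\]
and dividing by $s^2$ gives (\ref{op}). Part (i) is the case $\dim V=1$.

Summing (\ref{op}) over $i$ shows that $(1+r)E-E^2=r\sum_ie_i^*$ is positive semidefinite. So the eigenvalues of $E$ are at most $1+r$, and taking the trace of $E$ gives
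\[
\sum_j\dim V^{A_j}\le(1+r)\dim V .
\]
Apply this to $V=\Ind_X^G\mu$, which has dimension $[G:X]$ and satisfies $V^G=0$. Its restriction to $A_j$ contains $\Ind_{X\cap A_j}^{A_j}\mu$. So $V^{A_j}\ne0$ whenever $\mu$ is trivial on $X\cap A_j$, and (ii) follows. \eop

\subsection{The Frattini quotient}

From here to the end of Part II we assume that $s\le t$. By Theorem \ref{fro}, $G$ is a $p$-group, and $r\ge1$ is a power of $p$. Put
\[
\Phi=\Phi(G),\qquad v=[G:\Phi],\qquad b_i=|A_i\cap\Phi|,\qquad k_i=[G:A_i^*\Phi].
\]
Then $p\le k_i\le s$, and $k_i=s$ if and only if $\Phi\le A_i^*$. Call $A_i$ {\em free} if $b_i=1$. A free member embeds in $G/\Phi$, so it is elementary abelian. Let $m$ be the number of free members.

\begin{lemma}\label{count}
We have
\begin{equation}\label{first}
\sum_ib_i\le s+t-\frac sv\Big(r\sum_i(k_i-1)+r-t\Big),
\end{equation}
and for each $i$,
\begin{equation}\label{second}
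\sum_{j\ne i}(b_j-1)\le\frac{st(s-k_i)}{vb_i}.
\end{equation}
In particular,
\begin{equation}\label{mfree}
m\ge t+1-\frac{s-2}{p-1}\ge3 .
\end{equation}
\end{lemma}

\pf Let $Y_i$ be the group of characters of $G/\Phi$ which are trivial on $A_i$. It has order $vb_i/s$, and exactly $k_i$ of its elements are trivial on $A_i^*$. By Lemma \ref{av}(i),
\[
\frac vs\sum_ib_i=\sum_\lambda F(\lambda)\le(t+1)+(1+r)(v-1)-r\sum_i(k_i-1),
\]
where $\lambda$ runs over the characters of $G/\Phi$. This is (\ref{first}).

Now fix $i$. The same lemma gives
\[
\sum_{j\ne i}|Y_i\cap Y_j|=\sum_{\lambda\in Y_i}(F(\lambda)-1)=t+r(|Y_i|-k_i).
\]
The image of $A_j$ in $G/\Phi$ has order $s/b_j$, so $|Y_i\cap Y_j|\ge|Y_i|b_j/s$. Hence $\sum_{j\ne i}b_j\le t+t(s-k_i)/|Y_i|$, which is (\ref{second}).

Since $r\ge1$ and each $k_i\ge2$, the bracket in (\ref{first}) is positive. So $\sum_ib_i\le s+t-1$, that is, $\sum_i(b_i-1)\le s-2$. Each member which is not free contributes at least $p-1$ to this sum, and (\ref{mfree}) follows. \eop

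\section{EGQs with $s\le t$ have (*)}

We have just seen that there are many free members. We now show that there can only be few if some $A_i^*$ fails to contain $\Phi$.

\subsection{Members which do not contain $\Phi$}

\begin{lemma}\label{fail}
Suppose that $k_i<s$, and put $H=A_i^*\Phi$.
\begin{itemize}
\item[{\rm(i)}] There are at most $(1+r)k_i$ indices $j\ne i$ for which $A_j\cap H\le Z(A_j)$.
\item[{\rm(ii)}] If $p=2$, there are at most $(1+r)k_i/2$ indices $j\ne i$ for which $A_j$ is free.
\end{itemize}
\end{lemma}

\pf The subgroup $H$ is normal of index $k_i$ in $G$, and it contains $A_i^*$ properly. As $H$ is a $p$-group, it has a linear character $\lambda$ of order $p$ which is trivial on $A_i^*$.

We claim that $\lambda$ is not $G$-invariant. Otherwise $\ker\lambda$ is normal in $G$. By (\ref{mfree}) there is a free member $A_j$ with $j\ne i$. Since $G=A_i^*A_j$, the group $G/\ker\lambda$ is a quotient of $A_j$, so it is elementary abelian. Then $\ker\lambda$ contains both $\Phi$ and $A_i^*$, which contradicts $\lambda\neq1$.

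Write $\lambda^w(g)=\lambda(wgw^{-1})$ for $g\in H$ and $w\in G$, and note that $\lambda^w$ depends only on the coset $Hw$. Choose $w$ such that $\mu=\lambda^w\lambda^{-1}$ is nontrivial.

(i) Let $j\ne i$. As $G=HA_j$, the coset $Hw$ contains some $a\in A_j$. Then $\mu(g)=\lambda(aga^{-1}g^{-1})$ for all $g\in H$. So $\mu$ is trivial on $A_j\cap H$ if this group is central in $A_j$. Now apply Lemma \ref{av}(ii) with $X=H$.

(ii) The group $K=H\langle w\rangle$ contains $H$ with index $2$. The representation $\rho=\Ind_H^K\lambda$ consists of monomial $2\times2$ matrices with nonzero entries $\pm1$. Let $\nu(g)$ be the product of the two nonzero entries of $\rho(g)$. Then $\nu$ is a linear character of $K$, and its restriction to $H$ is $\lambda\lambda^w=\mu\ne1$.

For $g\in K\setminus H$ the matrix $\rho(g)$ is antidiagonal, so $\rho(g)^2$ is the scalar matrix $\nu(g)$. Hence $\nu(g)=1$ for every involution $g\in K\setminus H$. Let $A_j$ be free, with $j\ne i$. The set $(A_j\cap K)\setminus H$ is nonempty, so it generates $A_j\cap K$, and it consists of involutions. Therefore $\nu$ is trivial on $A_j\cap K$. Now apply Lemma \ref{av}(ii) with $X=K$. \eop

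\subsection{The normality theorem}

\begin{theorem}\label{star}
If $s\le t$, then $\Phi\le A_i^*$ for all $i$. In particular, (*) holds.
\end{theorem}

\pf We must show that $k_i=s$ for all $i$.

\smallskip
\textsc{Case 1: $p$ is odd or $s<t$.} Suppose first that $k_i=s/p$. For each $j\ne i$, the group $A_j\cap A_i^*\Phi$ is then normal of order $p$ in $A_j$, so it is central in $A_j$. Lemma \ref{fail}(i) gives $t\le(s+t)/p$. This forces $p=2$ and $s=t$, which we have excluded.

Suppose next that $k_i\le s/p^2$. Free members are abelian, so Lemma \ref{fail}(i) and (\ref{mfree}) give
\[
t-\frac{s}{p-1}<m-1\le\frac{s+t}{p^2}.
\]
We have $p\ge3$, or else $p=2$ and $t\ge2s$. In both cases the left side is at least $t/2$ and the right side is at most $3t/8$, a contradiction.

\smallskip
\textsc{Case 2: $p=2$ and $s=t$.} Here $r=1$. For every $i$, the number of free members other than $A_i$ is at most $k_i$. This is Lemma \ref{fail}(ii) if $k_i<s$, and it is trivial if $k_i=s$. Thus
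\begin{equation}\label{km}
k_i\ge m-1\ \text{ if $A_i$ is free},\qquad k_i\ge m\ \text{ otherwise}.
\end{equation}
Summing, we get $\sum_ik_i\ge sm$, so the bracket in (\ref{first}) is at least $s(m-2)$. We also have $\sum_ib_i\ge m+2(s+1-m)$. Therefore (\ref{first}) gives
\[
2s-(m-2)\le2s-\frac{s^2}{v}(m-2).
\]
Since $m\ge3$, we conclude that $v\ge s^2$.

We claim that $m\ge s/2+2$. This is clear if $m=s+1$. Otherwise, choose $i$ such that $A_i$ is not free. Then $vb_i\ge2s^2$. Also $k_i\ge m\ge3$ by (\ref{km}), so that $k_i\ge4$. There are $s-m$ other members which are not free, and (\ref{second}) gives
\[
s-m\le\frac{s^2(s-4)}{2s^2}=\frac s2-2 .
\]
This proves the claim. By (\ref{km}), every $k_i$ now exceeds $s/2$. As $k_i$ divides $s$, we have $k_i=s$. \eop

\begin{corollary}\label{starcor}
We have $G'=\Phi\le\bS=\bigcap_iA_i^*$. Each $A_i$ meets $\bS$ trivially and is elementary abelian.
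\end{corollary}

\pf Since $A_i^*$ is normal, it is the pointwise stabilizer of $L_i$. So $\bS=\bigcap_iA_i^*\ge\Phi$. By (K2) we have $A_i\cap\bS=1$, so all members are free. Then $G$ is generated by elements of order $p$. Hence $G/G'$ is elementary abelian, and $G'=\Phi$. \eop

This proves Main Theorem \ref{main1}(i).

\Part{PART II}{CENTRALITY}

\section{The nilpotency class}

Regard $\overline G=G/G'$ as a vector space over $\F_p$, and let $\overline{A_j}$ be the image of $A_j$ in it.

\subsection{Alternating forms}

\begin{lemma}\label{form}
Let $\omega$ be a nonzero alternating bilinear form on $\overline G$ for which every $\overline{A_j}$ is totally isotropic. Let $D^2$ be the index of its radical. Then
\[
t+1\le(1+r)(D+1).
\]
If $|G'|=t$, then $t\le D$.
\end{lemma}

\pf Let $R$ be the radical. The image of $A_j$ in $\overline G/R$ has order at most $D$, so at least $D-1$ nontrivial characters of $\overline G/R$ are trivial on $A_j$. If $M$ is the largest value of $F$ on the nontrivial characters of $\overline G/R$, we obtain
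\[
(t+1)(D-1)\le M(D^2-1).
\]
By Lemma \ref{av}(i), $M\le1+r$. If $|G'|=t$, then $A_jG'=A_j^*$ for all $j$ by Corollary \ref{starcor}, and the same lemma gives $M\le1$. \eop

\subsection{Class and exponent}

We write $\gamma_k$ for the terms of the lower central series of $G$, with $\gamma_2=G'$.

\begin{theorem}\label{class}
If $s\le t$, then $G$ has class at most $2$ and $G'$ is elementary abelian. The exponent of $G$ is $p$ if $p$ is odd, and divides $4$ if $p=2$.
\end{theorem}

\pf Suppose that $\gamma_3\ne1$, and choose a nonzero homomorphism $\varphi:\gamma_3/\gamma_4\to\F_p$. Then
\[
\tau(a,b,c)=\varphi([[a,b],c])
\]
defines a nonzero trilinear form on $\overline G$. It is alternating in $a,b$, and the Hall--Witt identity gives
\begin{equation}\label{jacobi}
\tau(a,b,c)+\tau(b,c,a)+\tau(c,a,b)=0 .
\end{equation}
Let $N=\{c\in\overline G\mid\tau(\cdot,\cdot,c)=0\}$. The map $c\mapsto\varphi([\,\cdot\,,c])$ embeds $\overline G/N$ in $\mathrm{Hom}(G'/\gamma_3,\F_p)$, so $[\overline G:N]\le|G'|/p$.

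Fix $c\notin N$, put $\omega=\tau(\cdot,\cdot,c)$, and let $D^2$ be the index of the radical of $\omega$. By (\ref{jacobi}), $N$ is totally isotropic for $\omega$. A totally isotropic subspace has index at least $D$, so
\[
p\le D\le|G'|/p .
\]
Each $A_j$ is abelian, so Lemma \ref{form} applies to $\omega$. By Corollary \ref{starcor} and (\ref{sbound}), we have $|G'|\le s^2/t\le s$.

If $|G'|=s$, then $s=t$, and the lemma gives $t\le D\le t/p$, a contradiction. So $|G'|\le s/p$. Then $2\le D\le s/4$, whence $s\ge8$ and $r\le t/8$. Now the lemma gives
\[
t+1\le(1+r)\Big(\frac s4+1\Big)=\frac{s+t}{4}+r+1\le\frac{5t}{8}+1,
\]
again a contradiction. So $\gamma_3=1$.

Now $G'$ is central, and it is generated by the commutators $[a,b]$ with $a,b\in\bigcup_iA_i$. These satisfy $[a,b]^p=[a^p,b]=1$. So $G'$ and $G/G'$ are elementary abelian, and the exponent of $G$ divides $p^2$. For odd $p$, the identity $(ab)^p=a^pb^p[b,a]^{p(p-1)/2}$ shows that $g\mapsto g^p$ is a homomorphism. It is trivial on each $A_i$, and so on $G$. \eop

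This proves Main Theorem \ref{main1}(ii).

\section{Fixed points and symmetries}

\subsection{Benson's congruence}

For $g\in G^\times$, let $k(g)$ be the number of indices $i$ with $g\in A_i^*$, and let $f(g)$ be the number of affine lines fixed by $g$.

\begin{lemma}\label{cong}
For each $g\in G^\times$ we have $k(g)t+f(g)\equiv0\pmod{1+r}$.
\end{lemma}

\pf Write $k=k(g)$ and $f=f(g)$. By (*), $g$ fixes exactly $1+ks$ points. The other $(t+1-k)s$ points collinear with $x$ are mapped to collinear points.

Suppose that an affine point $z$ is collinear with $z^g$. The line joining them is the only line of its type on $z$, and also on $z^g$, so it is fixed. No affine point is fixed, so none lies on two fixed lines. Hence exactly $sf$ affine points are mapped to collinear points. Theorem \ref{benson} now reads
\[
(t+1)(1+ks)+(t+1-k)s+sf\equiv st+1\pmod{s+t}.
\]
This simplifies to $s(kt+f)\equiv0\pmod{s(1+r)}$. \eop

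\begin{theorem}[Fixed element structure]\label{fix}
Let $s\le t$, and exclude the case where $s=t$ is even. Then $G'=\bS$, and the following hold.
\begin{itemize}
\item[{\rm(i)}] If $a\in A_i^\times$, then $a^G=a\bS$, $k(a)=1$ and $f(a)=st/|\bS|$.
\item[{\rm(ii)}] If $g\in A_i^*\setminus A_i\bS$, then $k(g)=1+r$ and $f(g)=0$.
\end{itemize}
\end{theorem}

\pf Under our hypothesis, $1+r$ is prime to $p$.

(i) Let $g\in a\bS$. Since $\bS$ lies in every $A_j^*$, (K2) gives $k(g)=1$. As $1+r$ does not divide $t$, Lemma \ref{cong} shows that $g$ fixes an affine line. This line has type $i$ by Observation \ref{basic}(i), so $g$ is conjugate to some $a'\in A_i$. Since $G/\bS$ is abelian and $A_i\cap\bS=1$, we have $a'=a$. Therefore
\[
a\bS\subseteq a^G\subseteq aG'\subseteq a\bS .
\]
So $a^G=a\bS$ and $G'=\bS$. The number of fixed points of $a$ on $G/A_i$ is $|C_G(a)|\cdot|a^G\cap A_i|/s=st/|\bS|$.

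(ii) An element fixing an affine line of type $j$ lies in $A_j\bS$, and $A_j\bS\cap A_i^*=\bS$ for $j\ne i$. So $f(g)=0$. By Lemma \ref{cong}, $k(g)$ is a positive multiple of $1+r$. On the other hand,
\[
\sum_{g\in A_i^*\setminus A_i\bS}(k(g)-1)=\sum_{j\ne i}|(A_i^*\cap A_j^*)\setminus\bS|=t(t-|\bS|).
\]
The left side has $s(t-|\bS|)$ terms, each at least $r=t/s$. So every term equals $r$. \eop

This proves Main Theorem \ref{main1}(iii).

\subsection{Implications}

The next corollary completes the proof of Main Theorem \ref{main1}.

\begin{corollary}\label{param}
Let $s<t$. If $G$ is abelian, then $s$ is an odd power of $r$. If $G$ is not abelian, then $s$ is an even power of $r$, and $|G'|$ is an odd power of $r$.
\end{corollary}

\pf Write $r=p^e$. Modulo $1+r$ we have $r\equiv-1$, and $p$ has multiplicative order $2e$. So a power of $p$ is congruent to $1$ precisely when it is an even power of $r$, and to $-1$ precisely when it is an odd power of $r$.

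Lemma \ref{cong}, applied to $a\in A_i^\times$, gives $s/|\bS|\equiv-1$. As $G'=\bS$, this settles the abelian case. If $\bS\ne1$, we also apply the lemma to an element of $\bS^\times$, which has $k=t+1$ and $f=0$. This gives $t\equiv-1$. Hence $s\equiv1$ and $|\bS|\equiv-1$. \eop

For example, the elation group of an EGQ of order $(q^2,q^3)$ has $|G'|=q$, by Corollary \ref{param} and (\ref{sbound}). This is the value for $\hH(4,q^2)$.

Property (*) also shows that the second elation group of \cite{Rost,Basic} has no analogue for $s\le t$.

\begin{corollary}
If $s\le t$, then $G$ is the only elation group about $x$.
\end{corollary}

\pf Let $W$ be the group of all automorphisms fixing $x$ linewise. Then $W=GW_y$, so $W_{u_0}=A_0^*W_y$. By (*) and Theorem \ref{whorl}, a nontrivial permutation induced by $W$ on $L_0\setminus\{x\}$ has at most one fixed point. A transitive group of degree $s$ with this property has exactly $s-1$ elements without fixed points, and so it has at most one sharply transitive subgroup.

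By (*), every elation group about $x$ induces a sharply transitive group on $L_0\setminus\{x\}$, so all of them induce the same group. Suppose that $g$ and $g_1$ lie in two elation groups and map $y$ to the same point. Then they agree on $u_0$, and hence on all of $L_0$. By Theorem \ref{whorl}, $g=g_1$. \eop

Our arguments leave the following open.

\begin{question}
Are $\hW(q)$ with $q$ odd, and $\hH(4,q^2)$, the only EGQs with $s\le t$ whose elation group is not abelian?
\end{question}

For odd $s=t$, Theorems \ref{square} and \ref{fix} reduce this to the case $1<|G'|<s$.

\Part{PART III}{THE EXTREMAL ORDERS}

\section{EGQs of order $(s,s^2)$ and $(t^2,t)$}

The two theorems of this section make up Main Theorem \ref{main2}.

\begin{theorem}
The elation group of an EGQ of order $(s,s^2)$ is elementary abelian.
\end{theorem}

\pf We have $\Phi(G)\le\bS$ by Corollary \ref{starcor}, and $\bS=1$ by (\ref{sbound}). \eop

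In the next theorem $G$ is not assumed to be a $p$-group.

\begin{theorem}
An EGQ of order $(t^2,t)$ is an STGQ.
\end{theorem}

\pf Here $s=t^2$ and $r=1/t$. Let $f_i$ and $\alpha_i$ be the permutation characters of $G$ on the affine lines of type $i$ and on $L_i\setminus\{x\}$, respectively. Put $\psi_i=f_i-\alpha_i$. We first show that $\psi_i$ does not depend on $i$.

The trivial character has multiplicity $0$ in $\psi_i$. Let $V$ be a nontrivial irreducible module. Its multiplicity in $\psi_i$ is the rank $d_i$ of the orthogonal projection $\pi_i=e_i-e_i^*$. For $j\ne i$ we have $G=A_i^*A_j$, so $e_i^*e_j=e_je_i^*=0$. It follows that $e_i^*E=e_i^*$, and that $\pi_ie_j^*=0$ for all $j$. With $U=\sum_j\pi_j$, equation (\ref{op}) now gives
\[
\pi_iU=\pi_iE=(1+r)\pi_i .
\]
Hence $U^2=(1+r)U$. Put $d=\sum_jd_j$. This is the trace of $U$, so $U$ has rank $d/(1+r)$.

For $\xi$ in the image of $U$ we have $\langle(U-\pi_i)\xi,\xi\rangle\ge r\|\xi\|^2$. So the rank of $U-\pi_i=\sum_{j\ne i}\pi_j$ is at least the rank of $U$. Thus $d-d_i\ge d/(1+r)$, that is,
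\[
d_i\le\frac{d}{t+1}.
\]
The right side is the average of $d_0,\dots,d_t$, so these numbers are all equal. Therefore $\psi_0=\dots=\psi_t$, and we call this character $\psi$.

For $g\in G^\times$ put $\beta(g)=-\psi(g)$. If $g$ fixes an affine line of type $j$, then $\psi_i(g)=0$ for $i\ne j$ by Observation \ref{basic}(i), so $\beta(g)=0$. Otherwise $\beta(g)=\alpha_i(g)$ for all $i$. In either case $0\le\beta(g)\le s$ and $\beta(g)\alpha_0(g)=\beta(g)^2$.

Since $G=A_0^*A_1$, we have $\langle f_1,\alpha_0\rangle=\langle\alpha_1,\alpha_0\rangle=1$. So $\psi$ is orthogonal to $\alpha_0$, as well as to the trivial character. As $\psi(1)=s(t-1)$, these two relations read
\[
\sum_{g\ne1}\beta(g)^2=s^2(t-1),\qquad\sum_{g\ne1}\beta(g)=s(t-1).
\]
Hence $\sum_{g\neq1}\beta(g)(s-\beta(g))=0$. So $\beta$ takes only the values $0$ and $s$, and it takes the value $s$ exactly $t-1$ times. An element with $\beta(g)=s$ fixes every $L_i$ pointwise, and conversely. Therefore $|\bS|=t$. \eop

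\Part{APPENDIX}{TRANSLATION NETS}

\section{Partial congruence partitions}

Let $G$ now be a group of order $s^2>1$. A {\em partial congruence partition} (PCP) of degree $n$ in $G$ is a set of $n$ subgroups of order $s$, the {\em components}, any two of which meet trivially. This is equivalent to a translation net of order $s$ and degree $n$. Always $n\le s+1$, and elementary abelian groups attain this bound.

The existence problem for translation nets \cite{HJ} asks how large $n$ can be in other groups. Let $s=p^e$ with $e\ge4$, and suppose that $G$ is not elementary abelian. The best bound known to us is Hachenberger's $n\le(p^{e-1}-1)/(p-1)$ \cite{HachPCP}, which extends Frohardt's theorem on $2$-groups \cite{FroPCP}. For fixed $p$ it is linear in $s$. The counting used in Lemmas \ref{count} and \ref{form} gives the true exponent for odd $p$.

\begin{theorem}\label{nets}
Let $G$ be a $p$-group of order $s^2$ which is not elementary abelian, and put $\kappa=p/(p-1)$. Then the degree of a PCP in $G$ satisfies
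\[
n\le\kappa^{4/3}s^{2/3}+\sqrt s+1 .
\]
If $s=q^3$ for an odd prime power $q$, then some nonabelian group of order $s^2$ has a PCP of degree $s^{2/3}+1$.
\end{theorem}

\subsection{Abelian components}

This step is the standard factorization argument; cf. \cite{HJ}. Suppose that there are at least three abelian components. Put $N=G^p$ if $G$ is abelian, and $N=Z(G)$ otherwise, so that $1<N<G$.

For distinct abelian components $A,B$ we have $N=(N\cap A)(N\cap B)$. This is clear if $G$ is abelian. In the other case, let $ab$ be central, with $a\in A$ and $b\in B$. Then $a$ centralizes both $A$ and $B$, so $a$ and $b$ are central.

Since there are three or more abelian components, they all meet $N$ in subgroups of order $\sqrt{|N|}$. So they induce PCPs in both $N$ and $G/N$. One of these groups has order at most $s$. Hence there are at most $\sqrt s+1$ abelian components.

\subsection{Nonabelian components}

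Let $A_i$, $i\in J$, be the nonabelian components. We must show that $|J|^3\le\kappa^4s^2$, and we may assume that $|J|\ge2$. Put
\[
b_i=|A_i\cap G'|\ge p,\qquad y_i=[G:A_iG']=sb_i/|G'|\ge p .
\]
We claim that
\begin{equation}\label{recip}
\sum_{i\in J}\frac1{y_ib_i}\le\kappa^2 .
\end{equation}

Write $M_k=\gamma_k/\gamma_{k+1}$. No $A_i$ contains $G'$, because another component meets $G'$ nontrivially. So there is a least $k\ge2$ for which the image of $\gamma_k(A_i)$ in $M_k$ is a proper subgroup. Call $k$ the {\em level} of $i$, let $\beta_i$ be the order of that image, and let $\Lambda_i$ be the group of characters of $M_k$ which are trivial on it. Then
\[
b_i\ge p^{k-2}\beta_i,\qquad|\Lambda_i|-1\ge\frac{|M_k|}{\kappa\beta_i}.
\]

\textsc{Level $2$.} A character $\lambda\ne1$ of $M_2$ defines a nontrivial alternating bicharacter $(g,g')\mapsto\lambda([g,g'])$ on $G$. Let $R\ge G'$ be its radical, of index $D^2$, where $D\ge p$. If $\lambda\in\Lambda_i$, then $A_i$ is totally isotropic, so $y_i\ge[G:A_iR]\ge D$. Thus at least $D-1$ nontrivial characters of $G/R$ are trivial on $A_i$. No such character is trivial on two components, so $\lambda$ lies in at most $D+1$ of the groups $\Lambda_i$. The sum of $1/y_i$ over these $i$ is therefore at most $1+1/p$. Summing over $\lambda$, we see that level $2$ contributes at most $\kappa(1+1/p)$ to (\ref{recip}).

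\textsc{Level $k\ge3$.} Let $i\ne j$ both have level $k$. Then $\gamma_{k-1}(A_i)$ and $\gamma_{k-1}(A_j)$ both map onto $M_{k-1}$. The commutator map $M_{k-1}\times M_1\to M_k$ is bilinear, and $G=A_iA_j$. So the images of $\gamma_k(A_i)$ and $\gamma_k(A_j)$ generate $M_k$, that is, $\Lambda_i\cap\Lambda_j=1$. It follows that $\sum1/\beta_i\le\kappa$, where $i$ runs over the indices of level $k$. Hence level $k$ contributes at most $\kappa p^{1-k}$ to (\ref{recip}).

The contributions add up to at most $\kappa(1+p^{-1}+p^{-2}+\cdots)=\kappa^2$, which proves (\ref{recip}).

Now put $\sigma=\max(s/|G'|,|G'|/s)\ge1$ and $w_i=\min(y_i,b_i)$, so that $y_ib_i=\sigma w_i^2$. The groups $A_i\cap G'$ meet pairwise trivially, and so do the groups of linear characters trivial on the $A_i$. Hence $\sum(b_i-1)<|G'|$ and $\sum(y_i-1)<s^2/|G'|$. Using the first inequality if $|G'|\le s$, and the second otherwise, we get $\sum w_i\le\kappa s/\sigma$. By H\"older's inequality and (\ref{recip}),
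\[
|J|^3\le\Big(\sum_{i\in J}w_i\Big)^2\sum_{i\in J}w_i^{-2}\le\frac{\kappa^2s^2}{\sigma^2}\cdot\sigma\kappa^2\le\kappa^4s^2 .
\]
This proves the upper bound.

\subsection{Examples}

Examples of order $p^6$ go back to Hachenberger \cite{HachPCP,HJ}; we write down a version over $\F_q$. Let $q$ be odd, and let $G=\F_q^3\times\F_q^3$ with multiplication
\[
(u,z)(u',z')=(u+u',\,z+z'+u\times u'),
\]
where $u\times u'$ is the cross product. This group is not abelian. Choose an irreducible polynomial $X^3+cX+d$ over $\F_q$, for instance the minimal polynomial of an element of $\F_{q^3}\setminus\F_q$ of trace zero. For $\alpha,\beta\in\F_q$ and $u=(\xi,\eta,\zeta)$, put
\[
n_{\alpha\beta}=(\alpha,\beta,-1),\qquad\ell_{\alpha\beta}(u)=(\beta\xi,\,(c\beta-d\alpha)\eta,\,0).
\]
The cross product of two vectors orthogonal to $n_{\alpha\beta}$ is a multiple of $n_{\alpha\beta}$. So
\[
A_{\alpha\beta}=\{(u,\ell_{\alpha\beta}(u)+\mu n_{\alpha\beta})\mid u\cdot n_{\alpha\beta}=0,\ \mu\in\F_q\}
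\]
is a subgroup of order $q^3$.

Let $(u,z)\in A_{\alpha\beta}\cap A_{\alpha'\beta'}$ with $(\alpha,\beta)\ne(\alpha',\beta')$, and suppose that $u\ne0$. Then $(\xi,\eta)\ne(0,0)$, and $(\alpha-\alpha',\beta-\beta')=\delta(-\eta,\xi)$ for some $\delta\ne0$. Computing $u\cdot z$ in both groups gives
\[
\delta(\xi^3+c\xi\eta^2+d\eta^3)=0,
\]
which is impossible. So $u=0$. Then $z$ is a multiple of both $n_{\alpha\beta}$ and $n_{\alpha'\beta'}$, so $z=0$.

Finally, the subgroup $\{((0,0,\zeta),(z_1,z_2,0))\mid\zeta,z_1,z_2\in\F_q\}$ meets each $A_{\alpha\beta}$ trivially. This gives $q^2+1$ components, and Theorem \ref{nets} is proved. \eop

\end{document}
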